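\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\e}{\varepsilon}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Exact Dynamical Decay Rate: Criterion and Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find a condition under which the exponential decay rate in expectation of an ergodic Schr\"odinger operator on $\ell^2(\Z)$ exists as a limit and equals the minimal Lyapunov exponent. We verify it at fixed frequency, wherever the Lyapunov exponent is positive, for typical analytic one-frequency potentials, for all analytic potentials of acceleration one, and for typical multi-frequency and skew-shift potentials.
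\end{abstract}

\maketitle

\section{Introduction}

Since Anderson's work \cite{An}, a localized medium has been described by a length. This length can be read from the decay of the stationary states. It can also be read from the averaged profile at which a wave packet stops spreading, and it is this second length which controls correlations in the electron gas \cite{AG}. The two need not agree, because the average may be dominated by rare samples. We show that for quasi-periodic media they do agree, in great generality.

Let $T$ be a uniquely ergodic homeomorphism of a compact metric space $\Omega$, with invariant measure $\mu$, and let $v\in C(\Omega,\R)$. We consider
\begin{equation}\label{H}
(H_\omega u)_n=u_{n+1}+u_{n-1}+v(T^n\omega)u_n
\end{equation}
on $\ell^2(\Z)$. Denote by $\Sigma$ the almost sure spectrum and by $L(E)$ the Lyapunov exponent. Throughout, $I$ is a bounded open interval which meets $\Sigma$, and
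$$L_I=\inf_{E\in I\cap\Sigma}L(E).$$
By Anderson localization (AL) on $I$ we mean that the spectrum in $I$ is pure point and the eigenfunctions decay exponentially. The averaged dynamics is measured by
$$
\mathcal P_n(I)=\int_\Omega\sup_{t\in\R}|\langle\delta_n,e^{-itH_\omega}\chi_I(H_\omega)\delta_0\rangle|\,d\mu,
$$
$$
\gamma_-(I)=\liminf_{|n|\to\infty}\frac{-\ln\mathcal P_n(I)}{|n|},\qquad
\gamma_+(I)=\limsup_{|n|\to\infty}\frac{-\ln\mathcal P_n(I)}{|n|}.
$$
Exponential dynamical localization in expectation (EDL) is the property $\gamma_-(I)>0$. If $I\supset\Sigma$, the projection $\chi_I(H_\omega)$ can be dropped.

\begin{Definition}
The family \eqref{H} has \emph{exact EDL} on $I$ if $H_\omega$ has AL on $I$ for a.e.\ $\omega$ and
$$\gamma_-(I)=\gamma_+(I)=L_I>0.$$
\end{Definition}

For analytic quasi-periodic potentials, the EDL results known to us concern the cosine. Jitomirskaya and Kr\"uger \cite{JK} proved EDL for the supercritical almost Mathieu operator with Diophantine frequency. Jitomirskaya, Kr\"uger and Liu \cite{JKL} proved that it is exact. Ge, You and Zhou \cite{GYZ} obtained EDL for long-range operators on $\Z^d$ with cosine potential, by Aubry duality and reducibility. They observed that the conclusion of \cite{JKL} was known for no other ergodic model, and asked whether it is a general phenomenon \cite[Section 1.3]{GYZ}. The three theorems below give an affirmative answer.

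\subsection{Exact EDL for typical one-frequency operators}

Let $T\theta=\theta+\alpha$ on $\T=\R/\Z$. We call $\alpha$ Diophantine if $\|n\alpha\|_{\R/\Z}\geq c|n|^{-\tau}$ for some $c>0$, $\tau\geq1$ and all $n\neq0$.

For general analytic $v$, Bourgain and Goldstein \cite{BG} proved that $L>0$ implies AL at a fixed phase for a.e.\ $\alpha$. For a fixed Diophantine $\alpha$ and large coupling, pure point spectrum is due to Eliasson \cite{El}, and AL was obtained recently in \cite{CSZ,WYZ}. These theorems do not identify the decay rate in expectation.

To say what typical means, fix $\e_0,h>0$ and $0<\sigma\leq1$. For $v_0\in C(\T^d,\R)$ put
\begin{equation}\label{family}
v_\zeta(\theta)=v_0(\theta)+\e_0\sum_{k\in\Z^d}\zeta_ke^{-h|k|^\sigma}
\big(\cos2\pi\langle k,\theta\rangle+\sin2\pi\langle k,\theta\rangle\big),
\end{equation}
where $\zeta\in[-1,1]^{\Z^d}$ carries the product of the normalized Lebesgue measures. For $\sigma=1$ the perturbation is analytic, and it is as small as we please on any given strip. This is the kind of prevalence \cite{HSY} used in Avila's global theory \cite{Av}.

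\begin{Theorem}\label{typical}
Let $\alpha$ be Diophantine, $v_0\in C^\omega(\T,\R)$ and $\sigma=1$. For a.e.\ $\zeta$, the family \eqref{H} with potential $v_\zeta$ has exact EDL on every $I$ such that $L>0$ on $\overline I$.
\end{Theorem}

\begin{Remark}
The result is non-perturbative and puts no restriction on the acceleration. The potential $v_\zeta$ is fixed, and $\mathcal P_n$ is an average over the phase only. We do not decide whether the exceptional set of $\zeta$ can be non-empty.
\end{Remark}

\subsection{Exact EDL for operators of acceleration one}

Let $\kappa(E)$ be Avila's acceleration (see Section \ref{analytic}). If it equals one, no potential has to be excluded.

\begin{Theorem}\label{typeone}
Let $\alpha$ be Diophantine and $v\in C^\omega(\T,\R)$. If $L>0$ and $\kappa=1$ on $\overline I\cap\Sigma$, then \eqref{H} has exact EDL on $I$.
\end{Theorem}

By \cite{Av}, this applies on the whole spectrum to $2\lambda\cos2\pi\theta$, $|\lambda|>1$, and to all of its small analytic perturbations, even or not. So the theorem of \cite{JKL} is stable. In the class of Theorem \ref{typeone}, AL was proved by Han and Schlag \cite{HS} for even potentials and by Ge and Jitomirskaya \cite{GJ} in general. Our proof does not use these localization results, nor duality.

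\subsection{Exact EDL for multi-frequency and skew-shift operators}

Now let $T$ be a uniquely ergodic homeomorphism of $\T^d$ such that, for some $C,c,\tau>0$,
\begin{equation}\label{base}
\operatorname{Lip}(T^n)\leq Cn^C,\qquad \dist(T^n\omega,\omega)\geq cn^{-\tau}\qquad(n\geq1,\ \omega\in\T^d).
\end{equation}
Distances are taken in the maximum norm. All Diophantine shifts and skew-shifts satisfy \eqref{base}. If $d\geq2$, almost every shift satisfies it with some $\tau<1$.

\begin{Theorem}\label{multi}
Assume \eqref{base} and $\sigma\tau<1$, and let $v_0$ be H\"older continuous. For a.e.\ $\zeta$, the Lyapunov exponent of $v_\zeta$ is continuous in $E$, and \eqref{H} with potential $v_\zeta$ has exact EDL on every $I$ such that $L>0$ on $\overline I$.
\end{Theorem}

Thus exact EDL is typical for analytic multi-frequency potentials, under an explicit condition of full measure on the frequency. It is also typical in the H\"older, $C^r$ and $C^\infty$ classes, over every Diophantine shift or skew-shift. Earlier, AL was proved for analytic potentials after elimination of frequencies \cite{BG,BGS}. Variation of the potential was used by Chan \cite{Ch} and Chulaevsky \cite{Chu}, at large coupling and with non-analytic variations.

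\begin{Remark}
In Theorem \ref{multi} an exceptional set is necessary. Take the shift on $\T^3$ with $\alpha_1$ sufficiently Liouville and a.e.\ $(\alpha_2,\alpha_3)$. For $v_0=4\cos2\pi\theta_1$ we have $L\geq\ln2$, and there are no eigenvalues \cite{AS}.
\end{Remark}

\subsection{Criterion of exact EDL}

The criterion of \cite{GYZ} starts from the shape of the eigenfunctions. Ours starts from the transfer matrix $A_N(\omega,E)$. An eigenfunction localized in $[1,N]$ makes $e^{-NL}A_N$ almost vanish at its energy. We measure how close this function comes to having a double zero.

\begin{Definition}
For $N\geq1$ put
$$
\rho_N(\omega,E)=\max\Big\{\big(e^{-NL(E)}\|A_N(\omega,E)\|\big)^{1/2},\ e^{-NL(E)}\|\partial_EA_N(\omega,E)\|\Big\}
$$
and $\rho_N(\omega)=\inf_{E\in I\cap\Sigma}\rho_N(\omega,E)$.
\end{Definition}

\begin{Theorem}\label{criterion}
Suppose that $L$ is continuous and positive on $\overline I$.
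\begin{enumerate}
\item If $0<p<1$ and $\int\rho_N^{-p}d\mu\leq e^{o(N)}$, then $H_\omega$ has AL on $I$ for a.e.\ $\omega$, and
$$pL_I\leq\gamma_-(I)\leq\gamma_+(I)\leq L_I.$$
\item The assumption of (1) holds with $p=2s-1$ if $\frac12<s<1$ and
\begin{equation}\label{moment}
\int_I\int_\Omega\Big(\frac{e^{NL(E)}}{\|A_N(\omega,E)\|}\Big)^sd\mu\,dE\leq e^{o(N)}.
\end{equation}
\end{enumerate}
In particular, if \eqref{moment} holds for $s$ arbitrarily close to $1$, then \eqref{H} has exact EDL on $I$.
\end{Theorem}

\begin{Remark}
Condition \eqref{moment} is a large deviation estimate averaged over the energy. Once its exponent exceeds $\frac12$, no separate elimination of double resonances is needed.
\end{Remark}

\subsection{Plan of the proof}

Theorem \ref{criterion} is proved in Section \ref{sec-crit}. It rests on a deterministic inequality at one energy and one scale.

In Section \ref{sec-one} we treat acceleration one. As in Goldstein--Schlag \cite{GS} and Han--Schlag \cite{HS}, we count zeros of a determinant in the complex phase. We do this at a complex energy and in each half-plane separately. A double zero of $A_N$ then forces two zeros on opposite sides of the real axis to come close. A positive harmonic function of the energy shows that this is rare.

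For typical potentials we prove \eqref{moment}. In Section \ref{sec-few} we reduce the Dirichlet determinant to a Schur complement on few sites. In Section \ref{sec-av} we move the potential at these sites by trigonometric polynomials, and take fractional moments in the spirit of Aizenman and Molchanov \cite{AM}. Over a circle rotation, independent control of $N$ sites by analytic perturbations costs a factor exponential in $N$, which would change the rate. We therefore control only a neighborhood of the chosen sites, using Lagrange interpolation along the orbit as in \cite{J}. The remaining error is absorbed by a stability lemma, which is proved in the Appendix.

\section{Preliminaries}

Constants $C,c>0$ may change from line to line, and $N$ is always large. Terms $o(N)$ are uniform in the phase and in $E\in\overline I$.

\subsection{Transfer matrices and determinants}

For finite $J\subset\Z$, let $H_J$ be the restriction of $H_\omega$ to $J$. Put $P_J=\det(E-H_J)$, $P_\emptyset=1$ and $G_J=(E-H_J)^{-1}$. By Jacobi's identity, the principal minor of $G_J$ indexed by $S\subset J$ equals $P_{J\setminus S}/P_J$. If $J=[x_1,x_2]$ and $x\leq y$, Cramer's rule gives
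\begin{equation}\label{cramer}
|G_J(x,y)|=|P_{[x_1,x-1]}P_{[y+1,x_2]}|/|P_J|.
\end{equation}
For a solution of $H_\omega u=Eu$ write $\vec u(x)=(u_{x+1},u_x)$. Then $\vec u(N)=A_N\vec u(0)$, where
\begin{equation}\label{entries}
A_N(\omega,E)=\prod_{x=N}^1\begin{pmatrix}E-v(T^x\omega)&-1\\1&0\end{pmatrix}
=\begin{pmatrix}P_{[1,N]}&-P_{[2,N]}\\P_{[1,N-1]}&-P_{[2,N-1]}\end{pmatrix}.
\end{equation}
We have $L(E)=\inf_N\frac1N\int\ln\|A_N\|d\mu$, and $L>0$ outside $\Sigma$.

By unique ergodicity, the eigenvalue distribution of $H_{[1,N]}$ converges weakly to the density of states, uniformly in $\omega$. So the Thouless formula gives, for fixed $\eta>0$,
\begin{equation}\label{thouless}
\tfrac1N\ln|P_{[1,N]}(E+i\eta)|\to L(E+i\eta)\quad\text{uniformly on }\Omega\times\overline I.
\end{equation}
It also gives $L(E+i\eta)\downarrow L(E)$ as $\eta\downarrow0$.

\begin{Lemma}\label{upper}
Let $L$ be continuous on $\overline I$. For each $\e>0$ there are $C_\e,r_\e>0$ such that
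$$\|\partial_E^jA_m(\omega,E')\|\leq C_\e e^{m(L(E)+\e)},\qquad j=0,1,2,$$
for all $m\geq0$, $\omega\in\Omega$, $E\in\overline I$ and complex $E'$ with $|E'-E|\leq r_\e$. For an analytic one-frequency potential the same holds for complex phases with $|\Im\theta|\leq r_\e$.
\end{Lemma}

\begin{proof}
For a continuous cocycle over a uniquely ergodic map, $\frac1m\sup_\omega\ln\|A_m\|$ converges to the Lyapunov exponent \cite{Fu}. So for each $E$ there is $m_0$ with $\sup_\omega\|A_{m_0}\|<e^{m_0(L(E)+\e/2)}$. This inequality survives small complex perturbations. Submultiplicativity, compactness of $\overline I$ and continuity of $L$ give the case $j=0$. Cauchy's estimate gives the others.
\end{proof}

\subsection{Analytic one-frequency cocycles}\label{analytic}

Let $v\in C^\omega(\T,\R)$ and let $\alpha$ be Diophantine. Then $L$ is continuous \cite{BJ}. By \cite[Lemma 1.1]{BG} there is $\sigma_0>0$ such that, for large $m$ and all $E\in\overline I$,
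\begin{equation}\label{ldt}
\mes\{\theta:\ln\|A_m(\theta,E)\|<mL(E)-m^{1-\sigma_0}\}\leq e^{-m^{\sigma_0}}.
\end{equation}
Let $L(E,y)$ be the Lyapunov exponent of $A_1(\cdot+iy,E)$. For real $E$ it is even and convex in $y$. The acceleration \cite{Av} is
$$\kappa(E)=\lim_{y\downarrow0}\frac{L(E,y)-L(E)}{2\pi y}.$$
Koksma's inequality and the discrepancy bound for Diophantine rotations \cite[Chapter 2]{KN} give
\begin{equation}\label{koksma}
\Big|\sum_{y\in J}\varphi(\theta-y\alpha)-|J|\int_\T\varphi\Big|\leq C|J|^{1-\frac1{2\tau}}\operatorname{Var}\varphi
\end{equation}
for every interval $J\subset\Z$ and every $\theta$.

\subsection{Estimates of Cartan and Minami}

We use Cartan's estimate \cite[Lecture 11]{Le} in the following form. Let $g$ be holomorphic in $|z|\leq100$, with $|g|\leq K$ and $K\geq2$. If $|g(z_0)|\geq K^{-1}$ for some $|z_0|\leq1$, then $|g|\geq2K^{-C_1}$ on some circle $|z|=r\in[2,3]$. Here $C_1$ is an absolute constant.

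We also use the generalized Minami estimate \cite{GV,BHS}. Let $H_0$ be a real symmetric $N\times N$ matrix, and let $\xi$ be uniformly distributed in $[-\delta,\delta]^N$. The probability that $H_0+\diag\xi$ has at least $k$ eigenvalues in a given interval of length $\eta$ is at most $(CN\eta/\delta)^k$, with $C$ absolute.

\section{Criterion of exact EDL}\label{sec-crit}

The main point is the following inequality.

\begin{Lemma}\label{key}
Let $N=4n$, $E\in\R$, $L=L(E)$ and $K\geq1$. Suppose that $\sup_\Omega\|A_m(\cdot,E)\|\leq Ke^{mL}$ for $0\leq m\leq N$. If $u$ is a real solution of $H_\omega u=Eu$ with $\|\vec u(x)\|\leq1$ for $0\leq x\leq N$, then
$$\rho_N(\omega,E)\,|u_{2n}u_{3n}|\leq4NK^2e^{-nL}.$$
\end{Lemma}

\begin{proof}
We may assume $u\neq0$. Let $\phi,\psi$ be real solutions with $\|\vec\phi(0)\|=\|\vec\psi(N)\|=1$. Their Wronskians with $u$ are at most $1$ in modulus. Write $\vec\phi(y)=c\,\vec u(y)+e$ with $e\perp\vec u(y)$. Then $|c|\leq\|\vec\phi(y)\|/\|\vec u(y)\|$ and $\|e\|\leq1/\|\vec u(y)\|$. Propagating from $y$ to $x$, we get
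\begin{equation}\label{prop}
\|\vec\phi(x)\|\,\|\vec u(y)\|\leq\|\vec\phi(y)\|+Ke^{L|x-y|},\qquad0\leq x,y\leq N.
\end{equation}
The same holds for $\psi$. We use \eqref{prop} with $y=2n$ for $\phi$ and with $y=3n$ for $\psi$. This gives
\begin{align*}
\|\vec\phi(x)\|\,|u_{2n}|&\leq2Ke^{2nL},&|\psi_xu_{3n}|&\leq2Ke^{nL}&&(2n\leq x\leq N),\\
|\phi_x|&\leq Ke^{xL},&|\psi_xu_{3n}|&\leq2Ke^{(3n-x)L}&&(0\leq x<2n).
\end{align*}
In both ranges $|\phi_x\psi_xu_{2n}u_{3n}|\leq4K^2e^{3nL}$. Differentiating the product \eqref{entries}, we find
$$\det\big((\partial_EA_N)\vec\phi(0),\vec\psi(N)\big)=\sum_{x=1}^N\phi_x\psi_x.$$
Since the unit vectors $\vec\phi(0)$ and $\vec\psi(N)$ are arbitrary,
$$e^{-NL}\|\partial_EA_N\|\,|u_{2n}u_{3n}|\leq4NK^2e^{-nL}.$$
The bound for $\vec\phi(N)$ gives $e^{-NL}\|A_N\|\,|u_{2n}|\leq2Ke^{-2nL}$. Take the square root and use $|u_{2n}u_{3n}|\leq|u_{2n}|^{1/2}$.
\end{proof}

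\begin{proof}[Proof of Theorem \ref{criterion}]
(1) Let $\nu_{x,y}$ be the spectral measure of $H_\omega$ for the pair $\delta_x,\delta_y$. Put
$$q(x,y)=\sup_t|\langle\delta_x,e^{-itH_\omega}\chi_I(H_\omega)\delta_y\rangle|,\qquad Q(x,y)=|\nu_{x,y}|(I).$$
Then $q\leq Q\leq1$, and the expectations of both depend only on $|x-y|$.

Let $N=4n$ and $\nu=\sum_{x=0}^{N+1}\nu_{x,x}$, a measure of mass $N+2$. For $\nu$-a.e.\ $E$, the real matrix $(d\nu_{x,y}/d\nu)_{0\leq x,y\leq N+1}$ is non-negative and has trace one. Its columns solve the eigenvalue equation on $[1,N]$. It is therefore a convex combination of matrices $(u_xu_y)$, where $u$ is a real solution with $\sum_{x=0}^{N+1}u_x^2=1$. By Lemma \ref{upper}, Lemma \ref{key} applies with $K=e^{o(n)}$. Integrating over $I\cap\Sigma$, we obtain for a.e.\ $\omega$
$$Q(2n,3n)\leq e^{-nL_I+o(n)}\rho_N(\omega)^{-1}.$$
Since $Q\leq Q^p$, it follows that $\int Q(0,n)d\mu\leq e^{-pL_I|n|+o(n)}$. Thus $\gamma_-(I)\geq pL_I$.

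Moreover, for a.e.\ $\omega$ and all $x$, $Q(x,y)$ decays exponentially in $y$. By the RAGE theorem the spectrum in $I$ is pure point. Eigenvalues are simple, so averaging over $t$ shows that a normalized eigenfunction with energy in $I$ satisfies
\begin{equation}\label{wiener}
|u_xu_y|\leq q(x,y).
\end{equation}
Hence the eigenfunctions decay exponentially.

Next we bound $\gamma_+$. Fix $\e>0$. For a.e.\ $\omega$ the eigenvalues are dense in $I\cap\Sigma$, so there is one with $L(E)<L_I+\e$. Its eigenfunction has $u_xu_{x+1}\neq0$ for some $x$. Indeed, otherwise $u$ would vanish at every second site and have constant modulus at the others. By Lemma \ref{upper},
$$\|\vec u(x+n)\|\geq C_\e^{-1}e^{-n(L_I+2\e)}\|\vec u(x)\|.$$
With \eqref{wiener} this gives
$$\liminf_{n\to\infty}e^{n(L_I+2\e)}\big(q(x,x+n)+q(x+1,x+1+n)\big)>0.$$
One value of $x$ serves for a set of $\omega$ of positive measure. Both terms have expectation $\mathcal P_n(I)$. So Fatou's lemma gives $\gamma_+(I)\leq L_I+2\e$.

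(2) Suppose that $\rho_N(\omega,E)\leq\rho\leq r_\e/2$. Taylor's formula and Lemma \ref{upper} give
\begin{equation}\label{taylor}
\|A_N(\omega,E')\|\leq C_\e e^{N(L(E)+\e)}\rho^2\qquad(E'\in\C,\ |E'-E|\leq2\rho).
\end{equation}
Take $\rho=2\rho_N(\omega)$ and a corresponding $E\in I\cap\Sigma$. If $\rho$ is small in terms of $\e$, the real $E'\in I$ in \eqref{taylor} have measure at least $\rho$ and satisfy $L(E')\geq L(E)-\e$. So in all cases
$$\rho_N(\omega)^{1-2s}\leq C_\e+C_\e e^{2\e N}\int_I\Big(\frac{e^{NL(E')}}{\|A_N(\omega,E')\|}\Big)^sdE'.$$
It remains to integrate over $\omega$.
\end{proof}

\section{Double zeros at acceleration one}\label{sec-one}

In this section the assumptions are those of Theorem \ref{typeone}.

\begin{Proposition}\label{double}
There is an absolute constant $C$ such that, for every $\e>0$ and all large $N$,
$$\mes\{\theta:\rho_N(\theta)<\rho\}\leq e^{C\e N}\rho\qquad\text{for all }\rho>0.$$
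\end{Proposition}

Put $M=20N$, and let $\pi_x$ be the projection onto $\delta_x$. We use the determinant with absorbing boundary conditions
$$f(z,E)=\det\big(E-H_{[1,M]}(z)+i\pi_1+i\pi_M\big),$$
where the phase $z$ is complex. If $A_M=(a_{jk})$, then \eqref{entries} gives $f=a_{11}+a_{22}+i(a_{21}-a_{12})$. So $|f|\leq4\|A_M\|$. For real arguments $|f|^2=\|A_M\|_{HS}^2+2$. For real $\theta$, the zeros of $f(\theta,\cdot)$ lie in the lower half-plane. Hence
\begin{equation}\label{flower}
|f(\theta,E)|\geq\|A_M(\theta,\Re E)\|\qquad(\theta\in\T,\ \Im E\geq0).
\end{equation}
If $\Im E>0$ and $|\Im z|<c\,\Im E$, the matrix defining $f$ has positive definite imaginary part. Therefore, for $\Im E>0$,
\begin{equation}\label{away}
f(z,E)=0\quad\Longrightarrow\quad|\Im z|\geq c\,\Im E.
\end{equation}
Matrices with positive definite imaginary part form a convex set. So $f(\cdot,E)$ has winding number zero along $\T$.

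\begin{Lemma}\label{count}
Let $N$ be large, and let $E$ be sufficiently close to $\overline I\cap\Sigma$, with $\Im E>0$. Then $f(\cdot,E)$ has at most $21N$ zeros, modulo $1$ and with multiplicity, in each of the strips $0<\pm\Im z<1/M$.
\end{Lemma}

\begin{proof}
By compactness it suffices to work near one $E_1\in\overline I\cap\Sigma$. Choose $y>0$ with $L(E_1,\pm y)<L(E_1)+1.01\cdot2\pi y$. The proof of Lemma \ref{upper} and the continuity of $L$ give, for $E$ near $E_1$ and large $N$,
$$\ln|f(\theta\pm iy,E)|\leq M\big(L(\Re E)+1.02\cdot2\pi y\big).$$
By \eqref{flower}, $\int_\T\ln|f(\theta,E)|d\theta\geq ML(\Re E)$. Since the winding number vanishes, Jensen's formula reads
$$\int_\T\ln\Big|\frac{f(\theta\pm iy,E)}{f(\theta,E)}\Big|d\theta=2\pi\sum_{f(z,E)=0,\ 0<\pm\Im z<y}(y-|\Im z|).$$
So the number of zeros in question is at most $1.02My/(y-1/M)\leq21N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{double}]
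Put $K=e^{\e N}$ and $r=M^{-\tau-1}$. All exponents of $K$ below are absolute constants. We may assume $\rho\leq K^{-C_1-3}$, since otherwise the claim is trivial. Fix $\theta_0\in\R$ and $E_0\in\overline I\cap\Sigma$, and let $g=e^{-ML(E_0)}f$.

\smallskip
\noindent\textbf{Step 1: choice of discs.}
By Lemma \ref{upper}, $|g|,|\partial_Eg|\leq K$ for $|\Im z|\leq100r$ and $E$ in a fixed neighborhood of $E_0$. By \eqref{ldt} and \eqref{flower}, every real interval of length $r$ contains a point where $|g(\cdot,E_0)|\geq K^{-1}$. Cartan's estimate gives discs $D_j$, $0\leq j<19N$, with centers $\theta_0-j\alpha$ and radii in $[2r,3r]$, such that
\begin{equation}\label{circle}
|g(z,E)|\geq K^{-C_1}\qquad\text{for }z\in\partial D_j,\ |E-E_0|\leq\delta:=K^{-C_1-1}.
\end{equation}
By the Diophantine condition these discs are disjoint modulo $1$.

\smallskip
\noindent\textbf{Step 2: zeros on both sides of the real axis.}
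Let $X$ be the set of real $(\theta,E)$ such that
$$|\theta-\theta_0|\leq r,\qquad|E-E_0|\leq\delta/4,\qquad\|A_N(\theta,E+i\rho)\|\leq Ke^{NL(E_0)}\rho^2.$$
Let $(\theta,E)\in X$. Since
$$A_M(\theta-j\alpha)=A_{M-N-j}(\theta+N\alpha)\,A_N(\theta)\,A_j(\theta-j\alpha),$$
we have $|g(\theta-j\alpha,E+i\rho)|\leq K^2\rho^2$ for every $j$. Divide $g(\cdot,E+i\rho)$ by the monic polynomial with the same zeros in $D_j$. By \eqref{circle} and the minimum principle, the quotient has modulus at least $K^{-C_1}$ in $D_j$. Hence
$$\prod_{z\in D_j,\ f(z,E+i\rho)=0}|\theta-j\alpha-z|\leq K^{C_1+2}\rho^2.$$
By \eqref{away}, every factor is at least $c\rho$. So each $D_j$ contains at least two zeros. If it contains exactly two, both lie within $K^{C_1+3}\rho$ of $\theta-j\alpha$.

By Lemma \ref{count}, the $19N$ discs contain at most $42N$ zeros. Thus at least $15N$ discs contain exactly two. Their $30N$ zeros cannot all lie in one half-plane, again by Lemma \ref{count}. We conclude that there are zeros $z\in D_j$ and $z'\in D_{j'}$ with
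\begin{equation}\label{pair}
\Im z>0>\Im z',\qquad|z+j\alpha-\theta|,\ |z'+j'\alpha-\theta|\leq K^{C_1+3}\rho.
\end{equation}

\smallskip
\noindent\textbf{Step 3: a harmonic function.}
On the half-disc $\{|E-E_0|<\delta,\ \Im E>0\}$ define
$$\Phi(E)=\sum_{j,j'}\ \sum_{z,z'}\Im\frac{-1}{(z+j\alpha)-(z'+j'\alpha)}.$$
Here $z$ runs over the zeros of $f(\cdot,E)$ in the upper half of $D_j$, and $z'$ over those in the lower half of $D_{j'}$. By \eqref{away} and \eqref{circle}, no zero crosses the boundary of these half-discs as $E$ varies. The sum is symmetric in each group of zeros, so $\Phi$ is harmonic. Every term is positive, and $\Phi(E)\leq CN^2/\Im E$.

Consider the upper half-disc of radius $\delta/2$ centered at $E_0+i\rho$. Its harmonic measure at $E_0+i\rho+i\delta/4$ has density at least $c/\delta$ on the middle half of the diameter. Therefore
$$\int_{|E-E_0|\leq\delta/4}\Phi(E+i\rho)\,dE\leq C\delta\,\Phi(E_0+i\rho+i\delta/4)\leq CN^2.$$
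Fix a real $E$. A pair of zeros satisfies \eqref{pair} for a set of $\theta$ of measure at most $K^C\rho$. If this set is non-empty, the pair contributes at least $K^{-C}/\rho$ to $\Phi(E+i\rho)$, by \eqref{away}. So the section of $X$ at $E$ has measure at most $K^C\rho^2\Phi(E+i\rho)$. It follows that
\begin{equation}\label{area}
\mes X\leq K^C\rho^2.
\end{equation}

\smallskip
\noindent\textbf{Step 4: conclusion.}
Cover $\T\times(\overline I\cap\Sigma)$ by $K^C$ rectangles $|\theta-\theta_0|\leq r$, $|E-E_0|\leq\delta/8$. Suppose that $E\in I\cap\Sigma$, that $(\theta,E)$ lies in one of them, and that $\rho_N(\theta,E)<\rho$. By \eqref{taylor} with $\e/3$ and the continuity of $L$, the corresponding set $X$ contains $\{\theta\}\times[E-\rho,E+\rho]$. By \eqref{area}, such $\theta$ have measure at most $K^C\rho$. Now sum over the rectangles.
\end{proof}

\section{Reduction to few sites}\label{sec-few}

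From now on $\Lambda=[1,N]$.

\subsection{Sparse eigenvalues}

\begin{Definition}
Let $a,b>0$ and $a+b<1$. The family \eqref{H} is \emph{$(a,b)$-sparse} on $I$ if, for all large $N$, all $\omega$ and all $E\in\overline I$, the matrix $H_\Lambda$ has at most $N^a$ eigenvalues within $e^{-N^b}$ of $E$.
\end{Definition}

\begin{Proposition}\label{few}
Let \eqref{H} be $(a,b)$-sparse on $I$. Then $L$ is continuous on $\overline I$. For large $N$ and every $(\omega,E)\in\Omega\times\overline I$ there is $S\subset\Lambda$ with $|S|\leq N^{2a}$ and
\begin{align}
\|G_{\Lambda\setminus S}(E)\|&\leq2e^{2N^b},\label{Gbound}\\
|P_{\Lambda\setminus S}(E)|&\geq e^{NL(E)-o(N)}.\label{Pbound}
\end{align}
\end{Proposition}

\begin{proof}
Put $\eta_M=e^{-2M^b}$, and let $M\leq N$ be large. Cutting an interval in two is a perturbation of rank two. Covering $\Lambda$ by blocks of length $M$, we see that $H_\Lambda$ has at most $CNM^{a-1}$ eigenvalues within $e^{-M^b}$ of $E$. We treat these eigenvalues and the others separately. For $M\leq M'\leq2M$ this gives
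$$0\leq\frac1N\ln\Big|\frac{P_\Lambda(E+i\eta_M)}{P_\Lambda(E+i\eta_{M'})}\Big|\leq CM^{a-1}M^b+e^{-2M^b}\leq CM^{a+b-1}.$$
The right side is summable over dyadic $M$. Letting $N\to\infty$ and using \eqref{thouless}, we find that $L(E+i\eta_M)\to L(E)$ uniformly on $\overline I$. So $L$ is continuous there. Summing instead from a large fixed $M$ up to $N$, and using \eqref{thouless} again, we get
\begin{equation}\label{complexP}
|P_\Lambda(E+i\eta_N)|\geq e^{NL(E)-o(N)}.
\end{equation}

Let $\eta=N\eta_N<1$. Choose $S\subset\Lambda$ which maximizes
$$\mathfrak m=\eta^{|S|}|P_{\Lambda\setminus S}(E)|.$$
Expanding the determinant in powers of $i\eta_N$, we obtain
\begin{equation}\label{expand}
|P_\Lambda(E+i\eta_N)|\leq\sum_{S'\subset\Lambda}\eta_N^{|S'|}|P_{\Lambda\setminus S'}(E)|\leq(1+\tfrac1N)^N\mathfrak m\leq3\mathfrak m.
\end{equation}
Together with \eqref{complexP}, this proves \eqref{Pbound}.

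By maximality and Jacobi's identity, the principal minors of $G_{\Lambda\setminus S}(E)$ of sizes one and two are bounded by $\eta^{-1}$ and $\eta^{-2}$. The matrix is symmetric, so all its entries are bounded by $2/\eta$. This proves \eqref{Gbound}.

Finally, Jacobi's identity and $\|G_\Lambda(E+2i\eta)\|\leq(2\eta)^{-1}$ give
$$\mathfrak m\leq\eta^{|S|}|P_{\Lambda\setminus S}(E+2i\eta)|\leq2^{-|S|}|P_\Lambda(E+2i\eta)|.$$
By sparseness, $|P_\Lambda(E+2i\eta)|\leq2(2N)^{N^a}|P_\Lambda(E+i\eta_N)|$. Comparing with \eqref{expand}, we get $2^{|S|}\leq6(2N)^{N^a}$. Hence $|S|\leq N^{2a}$.
\end{proof}

\subsection{The one-frequency case}

Put $\ell=\lfloor\sqrt N\rfloor$.

\begin{Proposition}\label{onefew}
Let $\alpha$ be Diophantine, $v\in C^\omega(\T,\R)$, and $L>0$ on $\overline I$. Let $0<a=b\leq\frac1{20}$. Then \eqref{H} is $(a,b)$-sparse on $I$. For large $N$, the set $S$ of Proposition \ref{few} also satisfies
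\begin{equation}\label{decay}
|G_{\Lambda\setminus S}(x,y)|\leq\exp(-N^{1/2-a})\qquad\text{for }|x-y|\geq\ell.
\end{equation}
\end{Proposition}

\begin{proof}
Let $m=\lceil(\ln N)^{2/\sigma_0}\rceil$ and $\e=\frac1{10}\min_{\overline I}L$. For $E\in\overline I$ consider the function
$$\theta\mapsto\|A_m(\theta,E)\|_{HS}^2-e^{2m(L(E)-\e)}.$$
It extends holomorphically to a fixed strip, where it is bounded by $e^{Cm}$. By \eqref{ldt} it exceeds $1$ somewhere on $\T$. By Jensen's inequality it has at most $Cm$ zeros on $\T$. So the set $\mathcal B$ where it is non-positive consists of at most $Cm$ arcs. By \eqref{ldt}, each arc has length at most $e^{-(\ln N)^2}$. Hence each contains at most one of any $N$ consecutive points of an orbit.

Call $x\in\Lambda$ \emph{singular} if $\theta+(x-\lfloor m/2\rfloor)\alpha\in\mathcal B$, and \emph{regular} otherwise. There are at most $Cm$ singular sites. Let $x$ be regular. By \eqref{entries} there is an interval $J$ with $m-2\leq|J|\leq m$, centered within distance $2$ of $x$, such that $|P_J|\geq\frac12e^{m(L-\e)}$. By \eqref{cramer} and Lemma \ref{upper}, $|G_J(x,y)|\leq Ce^{2\e m-L|x-y|}$. Consequently every sequence $u$ satisfies
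\begin{equation}\label{regular}
|u_x|\leq\tfrac12\max_{|y-x|\leq m}|u_y|+e^{Cm}\max_{|y-x|\leq m}|((E-H_\theta)u)_y|.
\end{equation}

Let $u$ belong to the spectral subspace of $H_\Lambda$ for the eigenvalues within $e^{-N^b}$ of $E$. Suppose that $u$ vanishes at the singular sites and within distance $m$ of the ends of $\Lambda$. Applying \eqref{regular} at a maximum of $|u|$, we get
$$\|u\|_\infty\leq2e^{Cm-N^b}\sqrt N\,\|u\|_\infty,$$
so $u=0$. The subspace thus has dimension at most $Cm\leq N^a$. This proves sparseness.

Write $G=G_{\Lambda\setminus S}$. To prove \eqref{decay}, we may assume that $x<y$ lie in the same component of $\Lambda\setminus S$. Between them there is an interval of at least $\ell/(Cm)$ regular sites. Let $z$ be a site at its middle, and let $u=G(\cdot,x)$. Iterating \eqref{regular}, we get
$$|u_z|+|u_{z+1}|\leq2^{-\ell/(Cm^2)}\|G\|.$$
The vector $(E-H_{\Lambda\setminus S})(\chi_{(z,\infty)}u)$ has norm at most $|u_z|+|u_{z+1}|$. So $|u_y|\leq2^{-\ell/(Cm^2)}\|G\|^2$, and \eqref{decay} follows from \eqref{Gbound}.
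\end{proof}

\section{Averaging over the potential}\label{sec-av}

Fix $N$, $\omega$, a real $E$, and $S\subset\Lambda$. Let $\Gamma$ be the block of $H_\Lambda$ with rows in $S$ and columns in $\Lambda\setminus S$. Then
\begin{equation}\label{schur}
P_\Lambda=P_{\Lambda\setminus S}\det F_S,\qquad F_S=E-H_S-\Gamma G_{\Lambda\setminus S}\Gamma^*,
\end{equation}
with $\det F_\emptyset=1$. We regard these objects as functions of $v$. Let $\mathcal G_S$ be the set of $v\in C(\T^d,\R)$ for which \eqref{Gbound} holds. Let $\mathcal G_S'$ be the subset on which \eqref{decay} holds as well. We write $\EE$ for the expectation in $\zeta$, with $v=v_\zeta$.

\begin{Lemma}\label{average}
There is $C_2=C_2(\e_0,h,\sigma,d)$ with the following property. Let $w_1,\dots,w_k$ be real trigonometric polynomials of degree at most $D$, where $D\geq1$. Let $\delta\sum_j\|w_j\|_\infty\leq e^{-C_2D^\sigma}$. Let $g\geq0$ be a Borel function on $C(\T^d,\R)$ such that
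$$(2\delta)^{-k}\int_{[-\delta,\delta]^k}g\Big(v+\sum_j\xi_jw_j\Big)d\xi\leq B\qquad\text{for every }v.$$
Then $\EE g\leq3B$.
\end{Lemma}

\begin{proof}
Freeze the coordinates of $\zeta$ of degree greater than $D$. There remain $m\leq(2D+1)^d$ coordinates. The trigonometric functions in \eqref{family} form an orthonormal basis. So adding $\sum\xi_jw_j$ translates the remaining coordinates, each by at most $1/m$ if $C_2$ is large. Let $\tilde g(\zeta)=g(v_\zeta)$ on $[-1,1]^m$ and $\tilde g=0$ elsewhere in $\R^m$. Averaging $\tilde g$ over these translations preserves its integral. The averaged function is at most $B$, and it vanishes outside a cube of side $2+2/m$. Hence $2^{-m}\int\tilde g\leq(1+1/m)^mB$.
\end{proof}

In the next lemma $|\cdot|$ denotes the largest modulus of an entry. For constant $B$ the lemma is the familiar consequence of the fact that the determinant is affine in each variable. The point is that it survives a Lipschitz perturbation. The proof is given in the Appendix.

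\begin{Lemma}\label{det}
There are an absolute constant $C_0$ and constants $C_s$, $0<s<1$, with the following property. Let $\mathcal C\subset\R^k$ be a cube of side $\delta$. Let $B$ map $\mathcal C$ to the real symmetric $k\times k$ matrices, with $|B(\xi)-B(\xi')|\leq C_0^{-k}|\xi-\xi'|$. Then
$$\int_{\mathcal C}|\det(\diag\xi+B(\xi))|^{-s}d\xi\leq C_s^{k^2}\delta^{k(1-s)}.$$
\end{Lemma}

\subsection{One frequency}

\begin{Proposition}\label{oneav}
In the setting of Theorem \ref{typical}, let $a=b=\frac1{20\tau}$ and $0<s<1$. For large $N$, all $\theta$, $E$ and all $S$ with $|S|\leq N^{2a}$,
$$\EE\big(\chi_{\mathcal G_S'}|\det F_S|^{-s}\big)\leq\exp(N^{4/5}).$$
\end{Proposition}

\begin{proof}
Let $k=|S|\geq1$ and $\tilde S=\{y\in\Lambda:\dist(y,S)\leq\ell\}$. For $x\in S$ put
$$w_x(\theta')=\prod_{y\in\tilde S\setminus\{x\}}\frac{\sin^2\pi(\theta'-\theta-y\alpha)}{\sin^2\pi(x-y)\alpha}.$$
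This polynomial has degree at most $3k\ell\leq3N^{3/5}$, and $w_x(\theta+y\alpha)=\delta_{xy}$ for $y\in\tilde S$.

To bound it, let $\varphi(\theta')=\max\{\ln|2\sin\pi\theta'|,-(\tau+1)\ln N\}$. Its variation is at most $C\ln N$. By the Diophantine condition, the truncation has no effect at the points $(x-y)\alpha$. Hence
$$\ln w_x(\theta')\leq2\sum_{y\in\tilde S\setminus\{x\}}\big(\varphi(\theta'-\theta-y\alpha)-\varphi(x\alpha-y\alpha)\big).$$
The set $\tilde S\setminus\{x\}$ is a disjoint union of at most $k+1$ intervals of length at most $3\ell$. So \eqref{koksma} gives
\begin{equation}\label{lagrange}
\ln\|w_x\|_\infty\leq Ck\ell^{1-10a}\ln N\leq N^{1/2-2a}.
\end{equation}
Thus Lemma \ref{average} is applicable with $\delta=\exp(-N^{2/3})$.

Fix $v$, and consider the potentials $v+\sum_{x\in S}\xi_xw_x$ with $\xi\in[-\delta,\delta]^S$. We may assume that one of them lies in $\mathcal G_S'$, since otherwise the integral in Lemma \ref{average} vanishes. Any two of them differ by at most $\delta^{3/4}$. By \eqref{Gbound} and the resolvent identity, $G=G_{\Lambda\setminus S}$ exists on the whole cube and varies by at most $\delta^{1/2}$. So \eqref{decay} holds on the cube with an extra factor $2$.

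Write $-F_S=\diag\xi+B(\xi)$. Then $\partial_{\xi_x}B=\Gamma GW_xG\Gamma^*$, where $W_x$ is multiplication by $w_x(\theta+y\alpha)$ on $\Lambda\setminus S$. The support of $W_x$ is at distance at least $\ell$ from the neighbors of $S$. By \eqref{decay} and \eqref{lagrange}, the Lipschitz constant of $B$ is at most
$$CkN\exp\big(N^{1/2-2a}-2N^{1/2-a}\big)\leq C_0^{-k},$$
because $k\leq N^{1/10}$. By Lemma \ref{det}, the mean of $|\det F_S|^{-s}$ over the cube is at most $C_s^{k^2}\delta^{-k}\leq\frac13\exp(N^{4/5})$. Lemma \ref{average} finishes the proof.
\end{proof}

\subsection{General base dynamics}

\begin{Proposition}\label{multiav}
In the setting of Theorem \ref{multi}, let $\sigma\tau<b<1$ and $a=(1-b)/5$.
\begin{enumerate}
\item For a.e.\ $\zeta$, the family with potential $v_\zeta$ is $(a,b)$-sparse on every bounded interval.
\item Let $0<s<1$. For large $N$, all $\omega$, $E$ and all $S$ with $|S|\leq N^{2a}$,
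$$\EE\big(\chi_{\mathcal G_S}|\det F_S|^{-s}\big)\leq\exp(N^{1-a}).$$
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $q=\lceil N^\tau/c\rceil$, with $c$ from \eqref{base}, and
$$\mathcal K(\theta)=\prod_{i=1}^d\Big(\frac{\sin\pi q\theta_i}{q\sin\pi\theta_i}\Big)^{2\lceil\ln N\rceil}.$$
Then $0\leq\mathcal K\leq1=\mathcal K(0)$, and $\mathcal K(T^x\omega-T^y\omega)\leq4^{-\ln N}\leq\frac1{2N}$ for $x\neq y$ in $\Lambda$. So the matrix $(\mathcal K(T^x\omega-T^y\omega))_{x,y\in\Lambda}$ has an inverse with absolute row sums at most $2$. We obtain real trigonometric polynomials $w_x$ of degree $O(N^\tau\ln N)$ with
$$w_x(T^y\omega)=\delta_{xy}\quad(x,y\in\Lambda),\qquad\|w_x\|_\infty\leq2.$$
Fix $b_0\in(\sigma\tau,b)$. Lemma \ref{average} applies to any subfamily of the $w_x$, with $\delta=\exp(-N^{b_0})$.

(1) Let $\eta=e^{-N^b}$ and fix an integer $k_0$. Use all the $w_x$, together with the Minami estimate. For fixed $(\omega,E)$, the probability that $H_\Lambda$ has at least $k_0$ eigenvalues within $3\eta$ of $E$ is at most
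$$3(CN\eta/\delta)^{k_0}\leq\eta^{k_0/2}.$$
The functions $v_\zeta$ are uniformly bounded and uniformly H\"older. In particular only a bounded set of energies matters. By \eqref{base} there is a net of at most $\eta^{-C}$ pairs $(\omega,E)$ which approximates every matrix $E-H_\Lambda$ within $2\eta$, for all $\zeta$. Here $C$ does not depend on $k_0$. Take $k_0>2C+2$ and apply the Borel--Cantelli lemma. Almost surely, for large $N$ and all $(\omega,E)$, there are fewer than $k_0$ eigenvalues within $\eta$ of $E$.

(2) Use the $w_x$ with $x\in S$, and let $k=|S|$. Adding $\sum\xi_xw_x$ does not change $G_{\Lambda\setminus S}$, and it adds $\diag\xi$ to $-F_S$. By Lemma \ref{det} with constant $B$ and by Lemma \ref{average}, the expectation is at most $3C_s^{k^2}\delta^{-k}\leq\exp(N^{1-a})$.
\end{proof}

\section{Proof of main results}

\noindent\textbf{Proof of Theorem \ref{typical}.}
Let $a=b=\frac1{20\tau}$. For rational $s\in(\frac12,1)$ and a positive integer $R$, put
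$$Y_N(\zeta)=\sum_{S\subset\Lambda,\ |S|\leq N^{2a}}\int_{-R}^R\int_\T\chi_{\mathcal G_S'}|\det F_S|^{-s}\,d\theta\,dE.$$
The sum has at most $(N+1)^{N^{2a}}$ terms. By Proposition \ref{oneav}, $\EE Y_N\leq e^{o(N)}$. By Markov's inequality and the Borel--Cantelli lemma, for a.e.\ $\zeta$ we have $Y_N(\zeta)\leq e^{o(N)}$ for all such $s$ and $R$.

Fix such a $\zeta$, and let $I\subset[-R,R]$ be an interval with $L>0$ on $\overline I$. Since $v_\zeta$ is analytic, Propositions \ref{few} and \ref{onefew} apply. For large $N$ and each $(\theta,E)\in\T\times I$ they give a set $S$, with $|S|\leq N^{2a}$ and $v_\zeta\in\mathcal G_S'$, which satisfies \eqref{Pbound}. By \eqref{entries} and \eqref{schur},
$$\|A_N(\theta,E)\|\geq|P_\Lambda(E)|\geq e^{NL(E)-o(N)}|\det F_S|.$$
So the left side of \eqref{moment} is at most $e^{o(N)}Y_N(\zeta)\leq e^{o(N)}$. Theorem \ref{criterion} gives AL and
$$(2s-1)L_I\leq\gamma_-(I)\leq\gamma_+(I)\leq L_I.$$
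Now let $s\to1$.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{typeone}.}
The Lyapunov exponent is continuous and positive on $\overline I$. By Proposition \ref{double}, $\int\rho_N^{-p}d\theta\leq e^{o(N)}$ for every $p<1$. Apply Theorem \ref{criterion}(1) and let $p\to1$.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{multi}.}
Take $a,b$ as in Proposition \ref{multiav}. By its first part, for a.e.\ $\zeta$ Proposition \ref{few} applies on every bounded interval. In particular $L$ is continuous. Define $Y_N$ as above, with $\mathcal G_S$ in place of $\mathcal G_S'$ and $d\mu$ in place of $d\theta$. The second part of Proposition \ref{multiav} gives $\EE Y_N\leq e^{o(N)}$. The rest of the proof of Theorem \ref{typical} applies without change.\qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{det}]
We use induction on $k$, with the symmetric pivoting of Bunch and Parlett \cite{BP}. The case $k=0$ is trivial. Let $k\geq1$ and $F(\xi)=\diag\xi+B(\xi)$. If $C_0\geq2$, then
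\begin{equation}\label{bilip}
\tfrac12|\xi-\xi'|\leq|F(\xi)-F(\xi')|\leq2|\xi-\xi'|.
\end{equation}
Call a dyadic subcube of $\mathcal C$ of side $r$ \emph{good} if $|F|\geq100r$ at its center. By \eqref{bilip}, $F$ vanishes at no more than one point. So the maximal good cubes cover $\mathcal C$ up to a null set. If a maximal good cube has side $r<\delta$, its parent is not good, and so $|F|\leq202r$ at its center. By \eqref{bilip}, all such centers lie in a set of diameter $Cr$. Hence there are at most $C^k$ maximal good cubes of each size.

Fix a good cube of side $r$, and let $\lambda$ be the value of $|F|$ at its center. On the cube, each entry of $F$ differs from its central value by at most $\lambda/100$. We choose a principal block $F_0$ of size $j\in\{1,2\}$ as follows. If some diagonal entry has modulus at least $\lambda/2$ at the center, we take that entry. Otherwise an off-diagonal entry has modulus $\lambda$ at the center, and we take the $2\times2$ principal block containing it. In the second case $|\det F_0|\geq(0.99^2-0.51^2)\lambda^2$. In both cases, on the whole cube,
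$$|\det F_0|\geq r^j,\qquad|F_0^{-1}|\leq C/\lambda,\qquad|F|\leq2\lambda.$$

Freeze the $j$ variables which belong to $F_0$, and denote the others by $\xi'$. In block notation, the Schur complement of $F_0$ is
$$\diag\xi'+B',\qquad B'=B_{11}-B_{10}F_0^{-1}B_{01}.$$
As functions of $\xi'$, the matrices $F_0,B_{01},B_{10},B_{11}$ have Lipschitz constant at most $C_0^{-k}$. Also $|B_{01}|=|B_{10}|\leq2\lambda$, because these are blocks of $F$. Since $j\leq2$, the Lipschitz constant of $B'$ is at most $CC_0^{-k}$ with $C$ absolute. This is at most $C_0^{-(k-j)}$ if $C_0\geq C$.

By the induction hypothesis and Fubini's theorem, the integral of $|\det F|^{-s}$ over the cube is at most $C_s^{(k-1)^2}r^{k(1-s)}$. Summing over the maximal good cubes, we get
$$\int_{\mathcal C}|\det F|^{-s}d\xi\leq\frac{C^kC_s^{(k-1)^2}}{1-2^{s-1}}\,\delta^{k(1-s)}\leq C_s^{k^2}\delta^{k(1-s)},$$
provided that $C_s\geq C/(1-2^{s-1})$.
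\end{proof}

\end{document}
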